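# Counting points of a random lattice: central limit theorems and a phase transition at volume $(e/2)^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Strömbergsson and Södergren proved a central limit theorem for the number of points of a random $n$-dimensional lattice in a set of volume $e^{o(n)}$. They asked what happens for larger volumes, where the moments diverge. We prove that their theorem holds for all symmetric sets of volume up to $(e/2-\varepsilon)^n$, and that $e/2$ is optimal. For balls we find the limit law at every volume tending to infinity. We also prove a central limit theorem for the central value of the Epstein zeta function. All these results follow from one formula for the characteristic function of an arbitrary square-integrable linear statistic.

## 1. Introduction

Let $L\subset\mathbb R^n$ be a Haar-random lattice of covolume 1. Its dual $L^*$ has the same law. For a Borel set $S=-S$, let $N(S)$ be the number of nonzero points of $L$ in $S$. The problem is to decide when sets $S_n\subset \mathbb R^n$ of volume $V_n\to\infty$ satisfy
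$$\frac{N(S_n)-V_n}{\sqrt{2V_n}}\Rightarrow\mathcal N(0,1)\qquad(n\to\infty).\tag{1}$$

Write $B(V)$ for the centred ball of volume $V$, $\omega_n$ for the volume of the unit ball, and $\hat f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}dx$.

### Previous results

- Rogers [2] and Södergren [3] proved Poisson limit laws at fixed volume. Schmidt and Kim obtained Poisson-type estimates for volumes up to order $n$.
- Strömbergsson and Södergren [4] proved (1) for $V_n=e^{o(n)}$, and convergence to Brownian motion for balls in the same range. For balls of volume $e^{cn}$ they showed that the normalized $k$-th moment diverges when $c>\frac{k-1}{k-2}\log(k-1)-\log k$. This threshold tends to $0$ as $k\to\infty$, so the direct method of moments fails for every $c>0$. They asked whether (1) extends to faster growth.
- Later work treats affine and congruence lattices (Alam–Ghosh–Han), symplectic lattices (Holm), and the short vectors of $L$ and $L^*$ jointly (Strömbergsson–Södergren). These limit theorems also stay at subexponential volume.
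- For the Epstein zeta function $E_n(L,s)=\sum_{v\ne0}|v|^{-2s}$, continued analytically, Södergren [5] found the limit law at $s=cn$ for $\frac14<c<\frac12$. The central point $s=n/4$ was left open.

This account is from memory, as I could not search the literature. To my knowledge, (1) was not known for balls of volume $e^{cn}$ for any $c>0$.

### New results

Call an $L^2$-bounded sequence of real functions $f_n$ on $\mathbb R^n$ **flat** if $\int f_n^2\min(1,|f_n|)\to0$.

**Theorem A (arbitrary sets).** Let $S_n=-S_n$ have volume $V_n\to\infty$.

1. The limit (1) holds if and only if $V_n^{-1/2}\,\widehat{1_{S_n}}$ is flat.
2. The limit (1) holds whenever $\big(n\log(e/2)-\log V_n\big)/n^{1/3}\to+\infty$.
3. If $V_n\le(e/2-\varepsilon)^n$ for a fixed $\varepsilon>0$, then the process $X_n(t)=\big(N(B(tV_n))-tV_n\big)/\sqrt{2V_n}$, $0\le t\le1$, converges in distribution to standard Brownian motion.

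**Theorem B (balls of every volume).** For every sequence $V_n\to\infty$,
$$\frac{N(B(V_n))-V_n}{\sigma_n\sqrt{2V_n}}\Rightarrow\mathcal N(0,1),\qquad\text{where}\quad \sigma_n^2=\frac2\pi\arcsin\min\Big(1,\frac{e}{2V_n^{1/n}}\Big).$$
In particular, balls satisfy (1) if and only if $\limsup V_n^{1/n}\le e/2$.

**Theorem C (the central value).**
$$\frac{E_n(L,n/4)}{\sqrt{2(1-\log2)\,n\,\omega_n}}\Rightarrow\mathcal N(0,1).$$

For integrable $f$, put
$$Z_f=Z_f(L)=\sum_{v\in L\setminus\{0\}}f(v)-\int f.$$
Section 3 extends this definition to $L^2$. The odd part of $f$ contributes nothing, so we consider even $f$.

**Theorem D (all linear statistics).** Let $\psi(u)=e^{iu}-1-iu+u^2/2$ and
$$\Psi(f)=-\|f\|_2^2+\frac12\int\psi(2f)+\frac12\int\psi(2\hat f).$$
For each fixed $K$, uniformly over real even $f$ with $\|f\|_2\le K$,
$$\mathbb E\,e^{iZ_f}=e^{\Psi(f)}+o(1)\qquad(n\to\infty).$$

A Poisson process of pairs $\pm v$ would give exactly the first two terms of $\Psi$. The theorem says that the only correction is the matching term from the dual lattice.

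### Relation to the source paper

Domb, Zamir and Feder [1] analyse random linear codes and lattices through a dichotomy. Given some codewords, a further codeword is uniform if its message is outside their span, and is determined otherwise. The dependent tuples ruin the usual inclusion–exclusion bound. The authors isolate those tuples and control them by a second-moment inequality.

We likewise isolate dependent tuples, here of every length. For Haar-random lattices the dichotomy is the classical Siegel–Rogers formula. In place of de Caen's inequality we apply Cauchy–Schwarz to pairs of bases of a dependent tuple, in both physical and Fourier space. The resulting bound, Proposition 1, is the main new step. It does not involve $\|f\|_1$ or the volume of the support of $f$.

## 2. Quoted tools

**(T1) Siegel–Rogers formula [2].** For $1\le r<n$ and Borel $G\ge0$ on $(\mathbb R^n)^r$,
$$\mathbb E\sum_{\substack{u_1,\dots,u_r\in L\\ \text{linearly independent}}}G(u_1,\dots,u_r)=\int G.$$

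**(T2) Sharp Hausdorff–Young inequality [6].** For $1<p\le2$ and $1/p+1/q=1$,
$$\|\hat u\|_q\le(p^{1/p}q^{-1/q})^{n/2}\|u\|_p.$$
For $p=4/3$ the constant is $\gamma^n$, where $\gamma=(16/27)^{1/8}<1$.

**(T3) Sharp Young inequality [6, 7].**
$$\iint|u(x)v(y)w(x+y)|\,dx\,dy\le(\sqrt3/2)^n\|u\|_{3/2}\|v\|_{3/2}\|w\|_{3/2}.$$

**(T4) Edmonds' base packing theorem [8].** A matroid of rank $r$ with rank function $\rho$ has $m$ disjoint bases if and only if $|X^c|\ge m(r-\rho(X))$ for all subsets $X$.

Taking parallel copies of elements gives a fractional form. If positive rationals $y_j$ satisfy $\sum_{j\notin X}y_j\ge r-\rho(X)$ for all $X$, then some random basis contains each $j$ with probability at most $y_j$.

Two standard Bessel estimates are stated in Section 7.

## 3. Sorting tuples by their span

A *weighted subspace* is a subspace $W\subset\mathbb R^k$ with a Haar measure $m$. If $W=0$, then $m$ is a positive point mass. View an element of $W^n$ as a $k\times n$ matrix with rows $x_1,\dots,x_k\in\mathbb R^n$, and define
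$$T_W(f_1,\dots,f_k)=\int_{W^n}\prod_{j=1}^kf_j(x_j)\,dm^{\otimes n}.$$

For $X\subset[k]$, let $\rho(X)$ be the dimension of the projection of $W$ to $\mathbb R^X$. This is a matroid rank function. Its bases are the sets $I$ for which $x_I$ is a coordinate system on $W$.

For a basis $I$, define the weight $p_I$ by $dm=p_I^{-1}dx_I$. Put $p_I=0$ for non-bases, and $H(W)=\max_Ip_I$. Call $W$ *admissible* if $p_I\ge1$ for every basis.

In the coordinates of a basis $I$, the space $W$ has equations $x_j=\sum_{i\in I}M_{ji}x_i$ for $j\notin I$. If $|I'|=|I|$, then
$$p_{I'}=p_I\,\big|\det M_{I'\setminus I,\;I\setminus I'}\big|.\qquad\text{In particular, } p_{I-i+j}=p_I|M_{ji}|.\tag{2}$$

**Duality.** The space $W^\perp$ has equations $\xi_i=-\sum_{j\notin I}M_{ji}\xi_j$ for $i\in I$. Give it the measure $p_I^{-1}d\xi_{I^c}$. By (2), its bases are the complements of the bases of $W$, with the same weights. Its rank function is
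$$\rho^\perp(X)=|X|-\dim W+\rho(X^c).$$
For Schwartz functions, Fourier inversion in the factors $j\notin I$ gives
$$T_W(f_1,\dots,f_k)=T_{W^\perp}(\hat f_1,\dots,\hat f_k).\tag{3}$$

**Connectedness.** Call $W$ *connected* if it is not a direct sum of subspaces of $\mathbb R^X$ and $\mathbb R^{X^c}$ for any nonempty proper $X$. Every $W$ is uniquely a direct sum of connected subspaces over the blocks of a partition of $[k]$. Also, $W$ is connected exactly when $W^\perp$ is.

**Rogers' moment formula.** Give each rational subspace $W$ the measure for which $W\cap\mathbb Z^k$ has covolume 1. Let the columns of $D$ be a basis of this lattice. Then $p_I=|\det D_I|$ is an integer, so $W$ is admissible. The signed minors determine $W$, so
$$\#\{W\text{ rational}:H(W)=h\}\le(k+1)(2h+1)^{2^k}.\tag{4}$$

A $k\times n$ matrix with rows in $L$ has a rational column space $W$. Since $D$ has an integer left inverse, the matrix is uniquely $DU$, where the rows of $U$ are linearly independent vectors of $L$. So (T1) gives, for $k<n$ and $f\ge0$,
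$$\mathbb E\Big(\sum_{v\in L}f(v)\Big)^k=\sum_{W\subset\mathbb R^k\text{ rational}}T_W(f,\dots,f).\tag{5}$$
If $r=\dim W$, then $T_W(|f|,\dots,|f|)\le H(W)^{-n}\|f\|_1^r\|f\|_\infty^{k-r}$. By (4), formula (5) therefore holds with absolute convergence for all Schwartz $f$ once $n>2^k+1$.

**Basic estimates.** By (T1),
$$\mathbb E|Z_f|\le2\|f\|_1.\tag{6}$$
For real $f\in L^1\cap L^2$ we may set $f(0)=0$ and use (5) with $k=2$. For $n\ge6$ this gives
$$\mathbb EZ_f^2=\sum_{\substack{a\ge1,\ b\neq0\\ \gcd(a,b)=1}}\int f(ax)f(bx)\,dx\le2\zeta(n/2)^2\|f\|_2^2\le4\|f\|_2^2.\tag{7}$$
Hence $f\mapsto Z_f$ extends continuously to $L^2$. For real even $f\in L^2$,
$$Z_f(L)=Z_{\hat f}(L^*)\quad\text{almost surely}.\tag{8}$$
For Schwartz $f$ this is Poisson summation, and the general case follows from (7).

## 4. The bound for dependent tuples

Define
$$\|f\|_*=\max\big(\|f\|_2,\|f\|_\infty,\|\hat f\|_\infty\big).$$
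This norm is unchanged by the Fourier transform and by multiplication by a character.

**Proposition 1.** For each $k$ there is $\delta=\delta_k>0$ with the following property. Let $W\subset\mathbb R^k$ be admissible, and let $f_1,\dots,f_k$ be complex Schwartz functions on $\mathbb R^n$ with $\|f_j\|_*\le1$. Then $T=T_W(f_1,\dots,f_k)$ satisfies:

- **(i)** $|T|\le H(W)^{-\delta n}$;
- **(ii)** $|T|\le2^{-\delta n}$, if $W$ is connected and $2\le\dim W\le k-2$.

The proof borrows two standard devices: Hölder's inequality over bases, from Brascamp–Lieb theory, and the principal partition of a matroid, which goes back to Kishi and Kajitani.

**Proof.** We use induction on $k$. For $k=1$, $T$ equals $H(W)^{-n}f_1(0)$ or $H(W)^{-n}\hat f_1(0)$, so the claim holds.

Let $k\ge2$, and let $\delta'\le1/4$ work for all smaller values of $k$. If $W$ is disconnected, its measure can be factored so that both summands are admissible. Both $T$ and $H$ are multiplicative, so (i) follows.

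Now assume that $W$ is connected. Put $r=\dim W$ and
$$\beta(X)=2\rho(X)-|X|.$$
The corresponding function for $W^\perp$ is $\beta^\perp(X)=k-2r+\beta(X^c)$. So the minimizers of $\beta^\perp$ are the complements of the minimizers of $\beta$.

### Case 1: no nonempty proper subset minimizes $\beta$

By (3), we may pass to $W^\perp$ if necessary and assume that $[k]$ is a minimizer. Then $k\ge2r$, and
$$|X^c|\ge2(r-\rho(X))+1\qquad(\emptyset\ne X\ne[k]).$$

Let $u_j$ be the probability that a uniformly chosen basis contains $j$. Put $\eta=1/(2k)$ and $y_j=(\frac12-\eta u_j)/(1-\eta)$. Then
$$\sum_jy_j=\frac{k/2-\eta r}{1-\eta}\ge r,$$
and for nonempty proper $X$,
$$\sum_{j\notin X}y_j\ge\frac{|X^c|-1}{2}\ge r-\rho(X).$$

Take the distribution on bases given by (T4), and mix it with the uniform distribution in proportions $1-\eta$ and $\eta$. The resulting distribution $\mu$ includes each element with probability at most $1/2$. It gives every basis mass at least $\tau=\eta2^{-k}$.

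Let $\Phi_I=\prod_{j\in I}|f_j(x_j)|^2$, so that $\int\Phi_I\,dm^{\otimes n}\le p_I^{-n}\le1$. Since $|f_j|\le1$, Hölder's inequality gives
$$|T|\le\int\prod_I\Phi_I^{\mu_I}\,dm^{\otimes n}\le\prod_Ip_I^{-n\mu_I}\le H(W)^{-\tau n}.\tag{9}$$
This proves (i).

For (ii), fix a basis $I$. Since $W$ is connected and $r\ge2$, some row $c$ of $M$ has two nonzero entries $M_{ca}$ and $M_{cb}$. Then $I'=I-a+c$ and $I''=I-b+c$ are bases, and
$$(\Phi_I\Phi_{I'}\Phi_{I''})^{1/3}=|f_a(x_a)f_b(x_b)f_c(x_c)|^{4/3}\prod_{i\in I\setminus\{a,b\}}|f_i(x_i)|^2.$$
Rescale $x_a,x_b$, apply (T3) in these two variables, and then integrate over the others. The integral of this function is at most
$$(\sqrt3/2)^n\,p_I^{-n}|M_{ca}M_{cb}|^{-n/3}=(\sqrt3/2)^n(p_Ip_{I'}p_{I''})^{-n/3}\le(\sqrt3/2)^n.$$
In (9), take weight $\tau$ from each of $I,I',I''$, and treat this function as one Hölder factor of weight $3\tau$. We obtain $|T|\le(\sqrt3/2)^{3\tau n}$, which proves (ii).

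### Case 2: a nonempty proper subset $A$ minimizes $\beta$

Let $W_1$ be the projection of $W$ to $\mathbb R^A$, and let $W_2=W\cap\mathbb R^{A^c}$ be the kernel of that projection. Factor $m$ into Haar measures on $W_1$ and $W_2$.

If $I_1,I_2$ are bases of $W_1,W_2$, then $I_1\cup I_2$ is a basis of $W$, of weight $p_{I_1}p_{I_2}\ge1$. Rescale the two measures inversely so that the least basis weight of $W_1$ is 1. Then both $W_1$ and $W_2$ are admissible.

For $X\subset A$, the inequality $\beta(X)\ge\beta(A)$ reads $|A\setminus X|\ge2(\rho(A)-\rho(X))$. By (T4), $W_1$ has two disjoint bases $I_1,I_1'$. The space $W_2^\perp\subset\mathbb R^{A^c}$ is the projection of $W^\perp$, and $A^c$ minimizes $\beta^\perp$. So $W_2^\perp$ also has two disjoint bases $J,J'$.

Put $I_2=A^c\setminus J$ and $I=I_1\cup I_2$, so that $p_I=p_{I_1}p_J$. Let $M$ be the matrix of $W$ in the basis $I$. Apply Fourier inversion to the $f_j$ with $j\in J$, and integrate out $x_{I_2}$. This gives
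$$T=p_I^{-n}\iint F(x_{I_1})\,G(\xi_J)\exp\Big(2\pi i\sum_{a\in I_1,\,j\in J}M_{ja}\,x_a\cdot\xi_j\Big)dx_{I_1}\,d\xi_J.\tag{10}$$
Here $F=\prod_{a\in A}f_a(x_a)$ is a function on $W_1^n$, and $G=\prod_{j\in A^c}\hat f_j(\xi_j)$ is a function on $(W_2^\perp)^n$.

*The diagonal blocks.* Cauchy–Schwarz over the two disjoint bases gives
$$p_{I_1}^{-n}\int|F|\,dx_{I_1}\le(p_{I_1}p_{I_1'})^{-n/2}\le1,$$
and likewise $p_J^{-n}\int|G|\,d\xi_J\le1$.

For fixed $\xi_J$, the exponential in (10) only multiplies the $f_a$ by characters. So the induction hypothesis applies to the $x$-integral. The same holds with the roles of $x$ and $\xi$ exchanged. Therefore
$$|T|\le H(W_1)^{-\delta'n},\qquad|T|\le H(W_2)^{-\delta'n}.\tag{11}$$

*The off-diagonal block.* Take any $a\in I_1$ and $j\in J$ with $M_{ja}\ne0$. Such a pair exists, since otherwise $W=W_1\oplus W_2$. By (T2), for $b\ne0$,
$$\Big|\iint u(x)v(\xi)e^{2\pi ib\,x\cdot\xi}dx\,d\xi\Big|\le\gamma^n|b|^{-n/4}\|u\|_{4/3}\|v\|_{4/3}.$$
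Apply this in (10) to the variables $x_a,\xi_j$, with all other variables fixed. The remaining phases are absorbed into $u$ and $v$. We get
$$|T|\le p_I^{-n}\gamma^n|M_{ja}|^{-n/4}\int\|F\|_{L^{4/3}(dx_a)}\,dx_{I_1-a}\ \int\|G\|_{L^{4/3}(d\xi_j)}\,d\xi_{J-j}.$$

We have $|F|\le F'\prod_{l\in I_1}|f_l(x_l)|$, where $F'=\prod_{l\in I_1'}|f_l(x_l)|$. Changing coordinates shows that
$$\|F'\|_{L^2(dx_{I_1})}\le(p_{I_1}/p_{I_1'})^{n/2}\le p_{I_1}^{n/2}.$$
Use Hölder's inequality in $x_a$, with $\frac34=\frac14+\frac12$, and then Cauchy–Schwarz in the other variables:
$$\int\|F\|_{L^{4/3}(dx_a)}\,dx_{I_1-a}\le\|f_a\|_4\prod_{l\in I_1-a}\|f_l\|_2\cdot\|F'\|_2\le p_{I_1}^{n/2}.$$
In the same way, the integral involving $G$ is at most $p_J^{n/2}$. Hence
$$|T|\le\gamma^np_I^{-n/2}|M_{ja}|^{-n/4}\le\gamma^n\min\big(1,|M_{ja}|^{-n/4}\big).\tag{12}$$
The last step uses $p_I\ge1$ and $p_I|M_{ja}|=p_{I-a+j}\ge1$. This proves (ii).

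For (i), assume $T\ne0$ and put $t=|T|^{-1/n}$. By (12), $t\ge1/\gamma>1$. The matrix $M$ consists of the matrices of $W_1$ and $W_2$, a zero block, and the off-diagonal block just treated. By (2), (11) and (12), all its entries have modulus at most $t^{1/\delta'}$, and $p_I\le t^{2/\delta'}$. So (2) gives
$$H(W)\le k!\,t^{(k+2)/\delta'}\le t^{1/\delta}$$
for some $\delta>0$ depending only on $k$. This proves (i). ∎

**Proposition 2.** Fix $k\ge2$. For $n\ge n_0(k)$ and real even Schwartz $f$, the $k$-th cumulant of $Z_f$ is
$$\kappa_k(Z_f)=O_k\big(2^{-\delta_kn}\|f\|_*^k\big)+\begin{cases}2\int f^2,&k=2,\\[2pt] 2^{k-1}\big(\int f^k+\int\hat f^{\,k}\big),&k\ge3.\end{cases}$$

**Proof.** Normalize so that $\|f\|_*=1$. The term $T_W$ is multiplicative over the connected components of $W$. Comparing (5) with the moment–cumulant formula shows that $\kappa_k$ is the sum of $T_W$ over connected rational $W$. These have dimension between $1$ and $k-1$.

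By Proposition 1(i) and (4), the terms with $H(W)\ge2$ total $O_k(2^{-\delta_kn})$. By Proposition 1(ii), so do the terms with $H(W)=1$ and $2\le\dim W\le k-2$.

The remaining subspaces are the $2^{k-1}$ lines spanned by vectors $(\pm1,\dots,\pm1)$, and their orthogonal complements. Each line contributes $\int f^k$. By (3), each complement contributes $\int\hat f^{\,k}$. The two families coincide for $k=2$ and are disjoint for $k\ge3$. ∎

Any real even $f$ with $\|f\|_*<\infty$ is an $L^2$-limit of real even Schwartz functions of no larger $*$-norm. To obtain them, convolve with a narrow Gaussian probability density and multiply by $e^{-\epsilon|x|^2}$. So Proposition 2, (7) and Fatou's lemma give, for all such $f$ and all large $n$,
$$(\mathbb EZ_f^4)^{1/4}\le C\|f\|_*,\tag{13}$$
with an absolute constant $C$.

## 5. Proof of Theorem D

We use the elementary bounds
$$|\psi(u)|\le\min(u^2,|u|^3),\qquad|\psi'(u)|\le\min(2|u|,u^2/2).$$
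They show that $\Psi$ is bounded and Lipschitz on $L^2$-bounded sets, uniformly in $n$.

**Step 1: the theorem holds uniformly over $\|f\|_*\le R$, for each fixed $R$.**

Suppose it fails along a sequence $f_n$. By (7) and the approximation above, we may take $f_n$ Schwartz. For $k\ge2$, the integrals $\int f_n^k$ and $\int\hat f_n^{\,k}$ are bounded by $R^k$ in absolute value. Pass to a subsequence along which they all converge.

By Proposition 2, each cumulant of $Z_{f_n}$ converges to a limit $\kappa_k$, with $\kappa_1=0$ and $|\kappa_k|\le(2R)^k$. The limiting moments have the entire exponential generating function $\exp\sum_k\kappa_kz^k/k!$. They therefore determine a unique law, and $Z_{f_n}$ converges to it. Thus
$$\mathbb Ee^{iZ_{f_n}}\to\exp\sum_{k\ge2}\frac{\kappa_ki^k}{k!}.$$
Expanding $\psi$ in its power series shows that $e^{\Psi(f_n)}$ has the same limit. This is a contradiction.

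**Step 2: removing the large values of $f$ and $\hat f$.**

Let $\|f\|_2\le K$ and $R\ge1$. Define
$$a=f\,1_{|f|>R},\qquad\hat b=\hat f\,1_{|\hat f|>R},\qquad g=f-a-b.$$
Then $\|a\|_1$ and $\|\hat b\|_1$ are at most $K^2/R$. Hence $\|\hat a\|_\infty$ and $\|b\|_\infty$ are also at most $K^2/R$. It follows that
$$\|g\|_\infty,\ \|\hat g\|_\infty\le R+K^2/R,\qquad\|g\|_2\le2K.$$
So Step 1 applies to $g$. By (6) and (8),
$$\mathbb E|Z_f-Z_g|\le4K^2/R.$$

It remains to compare $\Psi(f)$ with $\Psi(g)$. With $\phi(u)=e^{iu}-1-iu$, we can write
$$\Psi(h)=\tfrac12\int\phi(2h)+\tfrac12\int\psi(2\hat h).$$
Using $|\phi'|\le2$, $|\psi'(u)|\le u^2/2$ and $\|\hat h_1-\hat h_2\|_\infty\le\|h_1-h_2\|_1$, we obtain
$$|\Psi(h_1)-\Psi(h_2)|\le2\|h_1-h_2\|_1\big(1+\|h_1\|_2^2+\|h_2\|_2^2\big).$$
Apply this to $f$ and $f-a$. Then apply it to the Fourier transforms of $f-a$ and $g$, using $\Psi(\hat h)=\Psi(h)$. This gives $\Psi(f)-\Psi(g)=O_K(1/R)$. Therefore
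$$\limsup_{n\to\infty}\ \sup_{\|f\|_2\le K}\big|\mathbb Ee^{iZ_f}-e^{\Psi(f)}\big|=O_K(1/R).$$
Letting $R\to\infty$ proves the theorem. ∎

**Corollary 3.** Let $f_n$ be real and even, with $\|f_n\|_2\to\sigma$. If both $f_n$ and $\hat f_n$ are flat, then $Z_{f_n}\Rightarrow\mathcal N(0,2\sigma^2)$.

**Proof.** For each real $t$, flatness gives $\Psi(tf_n)\to-t^2\sigma^2$. Apply Theorem D and Lévy's continuity theorem. ∎

## 6. Proof of Theorem A

Write $V=V_n$ and $f=V^{-1/2}1_{S_n}$. Then $\|f\|_2=1$, and $f$ is flat because $V\to\infty$.

**Part 1.** If $\hat f$ is flat, Corollary 3 gives (1).

Conversely, (1) implies $\mathbb Ee^{iZ_f}\to e^{-1}$. Taking absolute values in Theorem D gives $\int\operatorname{Re}\psi(2\hat f)\to0$. For an absolute constant $c>0$,
$$\operatorname{Re}\psi(u)=\cos u-1+u^2/2\ge c\min(u^2,u^4).$$
So $\int\hat f^2\min(1,\hat f^2)\to0$, and Cauchy–Schwarz shows that $\hat f$ is flat.

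**Part 2.** Take $1/p=\frac12+\eta$ and $1/q=\frac12-\eta$, where $0<\eta\le\frac16$. Taylor expansion gives
$$\tfrac12\log(p^{1/p}q^{-1/q})=-\eta\log(e/2)+O(\eta^3).$$
Since $\|f\|_p=V^\eta$, (T2) yields
$$\|\hat f\|_q\le\exp\Big(-\eta\big(n\log(e/2)-\log V\big)+O(n\eta^3)\Big).\tag{14}$$
With $\eta=n^{-1/3}$, the right side tends to zero. Since $2<q\le3$, we have $u^2\min(1,|u|)\le|u|^q$. So $\hat f$ is flat.

**Part 3.** The same argument applies to every fixed linear combination $V^{-1/2}\sum_ja_j1_{B(t_jV)}$. Its squared $L^2$-norm is $\sum_{i,j}a_ia_j\min(t_i,t_j)$. So the finite-dimensional distributions of $X_n$ converge to those of Brownian motion.

For tightness, let $S$ be any symmetric set with $1\le\operatorname{vol}S\le(e/2-\varepsilon)^n$, and put $h=(\operatorname{vol}S)^{-1/2}1_S$. By (14) with a small fixed $\eta$, we have $\|\hat h\|_q\le e^{-cn}$, where $q>2$ and $c>0$ depend only on $\varepsilon$.

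Define $b$ by $\hat b=\hat h\,1_{|\hat h|>1}$. Then $\|\hat b\|_1$ and $\|b\|_2^2$ are at most $e^{-2cn}$. Consequently $\|h-b\|_*\le2$ and $\|b\|_*\le e^n$. By (7) and (13),
$$\|Z_{h-b}\|_4\le2C,\qquad\|Z_b\|_2\le2e^{-cn},\qquad\|Z_b\|_4\le Ce^n.$$
Interpolating between the last two bounds gives $\|Z_b\|_\alpha=O(1)$ for some fixed $\alpha\in(2,4)$. Hence $\|Z_h\|_\alpha=O(1)$, uniformly in $S$.

Apply this to spherical shells. For $s,t$ in the grid of mesh $1/\lfloor V\rfloor$, we obtain
$$\mathbb E|X_n(t)-X_n(s)|^\alpha\le C'|t-s|^{\alpha/2}.$$
By Kolmogorov's criterion, the polygonal interpolations of $X_n$ on this grid are tight in $C[0,1]$.

Finally, $N(B(tV))$ is monotone in $t$. So $X_n$ differs from its interpolation by at most the largest absolute grid increment plus $O(V^{-1/2})$. By tightness this tends to zero in probability. ∎

## 7. Proof of Theorem B

Put $\nu=n/2$. We use two facts about Bessel functions.

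- Landau's bound [9]: $|J_\nu(t)|\le\nu^{-1/3}$ for all $t\ge0$.
- Debye's approximation [10]: for fixed $\epsilon>0$, uniformly in $s\ge1+\epsilon$,
$$J_\nu(\nu s)=\sqrt{\frac2{\pi\nu}}\,(s^2-1)^{-1/4}\Big(\cos\big(\nu\chi(s)-\tfrac\pi4\big)+O_\epsilon(1/\nu)\Big),$$
where $\chi(s)=\sqrt{s^2-1}-\arccos(1/s)$.

Using the first for $s\le2$ and the second for $s\ge2$ gives
$$|J_\nu(\nu s)|\le C\nu^{-1/3}s^{-1/2}\qquad(s>0).\tag{15}$$

Let $f=V^{-1/2}1_{B(V)}$. Use the radial variable $w=\omega_n|\xi|^n$, under which Lebesgue measure becomes $dw$. The classical formula for the Fourier transform of a ball reads
$$\hat f(\xi)=w^{-1/2}J_\nu(\nu yw^{1/n}),\qquad y=\frac{2V^{1/n}\,\Gamma(\nu+1)^{1/\nu}}{\nu}=(1+o(1))\frac{2V^{1/n}}e.$$
Note that $\sigma_n^2\asymp V^{-1/n}\asymp1/y$.

**The Fourier mass outside the ball of volume 1.** We have $\int_{w>1}\hat f^2=Q_\nu(y)$, where
$$Q_\nu(z)=2\nu\int_z^\infty J_\nu(\nu s)^2\,\frac{ds}s.$$
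By Plancherel, $Q_\nu(0)=1$. For $z\ge1+\epsilon$, Debye's approximation gives
$$Q_\nu(z)=\frac2\pi\int_z^\infty\frac{1+\sin(2\nu\chi(s))+O_\epsilon(1/\nu)}{s\sqrt{s^2-1}}\,ds=\big(1+O_\epsilon(1/\nu)\big)\frac2\pi\arcsin\frac1z.$$
Here the oscillating term is $O\big(1/(\nu(z^2-1))\big)$, by integration by parts with $\chi'(s)=\sqrt{s^2-1}/s$.

For $z\le1+\epsilon$ we have $Q_\nu(1+\epsilon)\le Q_\nu(z)\le1$. Since $\epsilon$ is arbitrary,
$$Q_\nu(z)\sim\frac2\pi\arcsin\min(1,1/z)\quad\text{uniformly in }z>0.$$
The logarithm of the right side is uniformly continuous in $\log z$. Therefore $Q_\nu(y)\sim\sigma_n^2$.

**Splitting the statistic.** Put $u=\hat f\,1_{w\le1}/\sigma_n$ and $h=\hat f\,1_{w>1}/\sigma_n$. We have just shown that $\|h\|_2\to1$. By (15),
$$\|h\|_\infty=O(\nu^{-1/3}),\qquad\|u\|_1\le C'\nu^{-1/3}\int_0^1w^{-1/2-1/(2n)}dw=O(\nu^{-1/3}).$$
Since $\hat h=f/\sigma_n-\hat u$, we also have
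$$\|\hat h\|_\infty\le O\big(V^{-1/2+1/(2n)}\big)+\|u\|_1\to0.$$

By (8),
$$Z_f(L)/\sigma_n=Z_h(L^*)+Z_u(L^*).$$
The first term converges to $\mathcal N(0,2)$ by Corollary 3. The second tends to zero in probability by (6). ∎

The proof explains the transition. Beyond volume $(e/2)^n$, part of the Fourier mass of the ball lies so close to the origin that $L^*$ typically has no nonzero point there. That part contributes to the variance but not to the limit law.

## 8. Proof of Theorem C

Let $s=n/4$ and $\theta_t(x)=e^{-\pi t|x|^2}$. Riemann's integral representation of the Epstein zeta function, valid for $0<s<n/2$, is
$$\pi^{-s}\Gamma(s)E_n(L,s)=\int_0^\infty t^{s-1}\Big(\sum_{v\in L}\theta_t(v)-1-t^{-n/2}\Big)dt=\int_0^\infty t^{s-1}Z_{\theta_t}(L)\,dt.$$

Put $c_n=\pi^s/(\Gamma(s)\sqrt{\omega_n})$ and
$$F=c_n\int_{2/e}^{e/2}t^{s-1}\theta_t\,dt,\qquad G=c_n\int_{e/2}^\infty t^{s-1}\theta_t\,dt.$$
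Both functions are integrable. Since $\hat\theta_t=t^{-n/2}\theta_{1/t}$, we have $\hat F=F$. Poisson summation on the range $t<2/e$ gives
$$\omega_n^{-1/2}E_n(L,n/4)=Z_F(L)+Z_G(L)+Z_G(L^*).\tag{16}$$

Let $\ell=\frac n2\log(e/2)$. Let $U$ be a Gamma random variable of shape $s$ and scale 1, and set
$$Y=\tfrac n2\log U-\log\Gamma(\tfrac n2+1)-\ell.$$
The variable $\log U$ has mean $\log s+O(1/n)$ and variance $O(1/n)$. Stirling's formula then gives $\mathbb E|Y|=O(\sqrt n)$.

With $w=\omega_n|x|^n$, the substitution $t\mapsto\pi|x|^2t$ yields
$$F(x)=w^{-1/2}\,\mathbb P(Y\le\log w\le Y+2\ell),\qquad G(x)=w^{-1/2}\,\mathbb P(\log w\le Y).$$

**The terms involving $G$.** We have $\|G1_{w\le1}\|_1\le2$ and $\|G1_{w>1}\|_2^2\le\mathbb E|Y|$. By (6) and (7), $\mathbb E|Z_G|=O(n^{1/4})$.

**The main term.** If $Y'$ is an independent copy of $Y$, then
$$\|F\|_2^2=\mathbb E\big(2\ell-|Y-Y'|\big)_+=2\ell+O(\sqrt n).$$
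Moreover $\int_{w\le1}F^2\le\mathbb E|Y|=O(\sqrt n)$, and $0\le F\le1$ where $w>1$. So $F/\sqrt{2\ell}$ is flat, equals its own Fourier transform, and has norm tending to 1. By Corollary 3,
$$Z_F/\sqrt{4\ell}\Rightarrow\mathcal N(0,1).$$
Since $4\ell=2(1-\log2)n$, the theorem follows from (16). ∎
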